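\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\core}{\operatorname{Core}}
\newcommand{\heading}[1]{\par\bigskip\noindent\textbf{\Large #1}\par\nobreak\medskip}

\begin{document}
\title[Thompson's group and the approximation property]{On Thompson's group $F$\\ and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thompson's group $F$ does not have the approximation property of Haagerup and Kraus. Its reduced C*-algebra therefore fails the operator approximation property.

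\vskip2mm\noindent
\textsc{R\'esum\'e.}~Nous \'etablissons que le groupe $F$ de Thompson ne poss\`ede pas la propri\'et\'e d'approximation de Haagerup et Kraus. Sa C*-alg\`ebre r\'eduite n'a donc pas la propri\'et\'e d'approximation au sens des espaces d'op\'erateurs.
\end{abstract}
\maketitle

\heading{The approximation property}

A discrete group $G$ has the \emph{approximation property} (AP) of Haagerup and Kraus~\cite{HK} if it satisfies the following weak form of amenability:

\smallskip
\textsl{The constant function $\one$ is a weak-* limit of finitely supported functions in the space of Herz--Schur multipliers of $G$.}
\smallskip

Recall that $\varphi\colon G\to\C$ is a \emph{(Herz--Schur) multiplier} if there are bounded maps $\alpha,\beta$ from $G$ to a Hilbert space with
$$\varphi(s^{-1}t)=\langle\beta(t),\alpha(s)\rangle\qquad(s,t\in G).$$
Its norm $\|\varphi\|$ is the least possible value of $\sup\|\alpha\|\cdot\sup\|\beta\|$; see~\cite{BF}. We extend $\varphi$ linearly to $\C[G]$ and set $\|x\|_Q=\sup\{|\varphi(x)|:\|\varphi\|\leq1\}$. The completion $Q(G)$ of $\C[G]$ for this norm is the predual that defines the weak-* topology~\cite{DCH}.

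Asking for a \emph{bounded} approximating net gives weak amenability~\cite{CH}. The AP is much less restrictive. It passes to subgroups and extensions~\cite{HK}, and hence holds for the lamplighter group over a non-abelian free group, which is not weakly amenable~\cite{OP,Oz}. The classical groups without the AP are the non-exact ones (see~\cite{Os}) and the lattices in simple Lie groups of higher rank, by work of Lafforgue--de la Salle~\cite{LdS} and Haagerup--de Laat~\cite{HdL}.

\medskip

Let $F$ be Thompson's group of piecewise dyadic affine homeomorphisms of $[0,1]$, with its standard generators $x_0,x_1$; see~\cite{CFP}. It was recently proved that $F$ is not amenable~\cite{OAI}. Fujiwara~\cite{Fu} deduced that $F$ is not weakly amenable, which answered a question recorded by Guentner and Higson. There remains the weakest of the three properties:

\smallskip
\textsl{Does $F$ have the approximation property?}

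\begin{theorem}\label{main}
The group $F$ does not have the AP. More precisely, there is a sequence in $\C[F]$ which is Cauchy for $\|\cdot\|_Q$, which tends to zero coefficientwise, and in each term of which the coefficients add up to~$1$.
\end{theorem}

The limit of such a sequence is a weak-* continuous functional that vanishes on finitely supported functions and not on $\one$. For a discrete group, the AP is equivalent to the operator approximation property of the reduced C*-algebra and to the weak-* operator approximation property of the von Neumann algebra~\cite{HK}. Hence:

\begin{corollary}
If a discrete group $G$ contains $F$, then $C^*_r(G)$ fails the operator approximation property and $L(G)$ fails the weak-* operator approximation property.
\end{corollary}

\begin{remark}
The group $F$ has no non-abelian free subgroup~\cite{BS} and has the Haagerup property~\cite{Fa}. The strategy of looking for a Cauchy sequence in the predual comes from~\cite{LdS,HdL}, where the terms are probability measures. Here the Haagerup property forces the terms to be unbounded in $\ell^1(F)$.
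\end{remark}

\begin{remark}
Theorem~\ref{main} does not decide whether $F$ is exact.
\end{remark}

The proof attaches to each multiplier on $F$ a complex measure on labellings of an infinite tree. We then show that a certain event of infinite depth is determined at finite depth, up to an error which is small \emph{uniformly} over the unit ball of multipliers. The non-amenability of $F$ is used only in Proposition~\ref{trees}.

Three ideas are borrowed. Turning multipliers into almost positive, almost invariant functionals on amenable subgroups is due to Ozawa and Popa~\cite{OP}. Restoring a noisy signal by iterated majority goes back to von Neumann~\cite{vN}. The monotone sequences of trees in Proposition~\ref{trees} are akin to those found by Moore~\cite{Mo} in his study of F\o lner sets of $F$.

\medskip

We shall need the following standard facts (compare~\cite{CH,DCH}).

\begin{lemma}\label{Q}
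Let $G,H$ be groups and $x\in\C[G]$.
\begin{itemize}
\item[(i)] One has $\|axb\|_Q\leq\|a\|_1\|x\|_Q\|b\|_1$ for $a,b\in\C[G]$. Embedding $G$ in a larger group does not increase $\|x\|_Q$.
\item[(ii)] If $G$ is amenable, then $\|x\|_Q\leq\|x\|_{C^*_r(G)}$.
\item[(iii)] If $y\in\C[H]$, then $\|x\otimes y\|_Q\leq\|x\|_Q\|y\|_Q$ in $\C[G\times H]$.
\end{itemize}
\end{lemma}

\begin{proof}
Point~(i) holds because translation and restriction do not increase the norm of a multiplier. That norm is also the Schur multiplier norm of the kernel $\varphi(s^{-1}t)$. It is thus the supremum of $|\varphi|$ on the set $S_G$ of all elements $\sum a_{st}u_sv_t\,s^{-1}t$, where $a$ is a finite matrix of norm at most one and $u,v$ are unit vectors.

For~(ii), let $a_{st}=x(s^{-1}t)/\|x\|_{C^*_r(G)}$ on a right F\o lner set, let $u=v$ be the normalized indicator function of that set, and pass to the limit.

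For~(iii), let $\varphi$ be a multiplier on $G\times H$ with $\|\varphi\|\leq1$. Since $S_G\otimes S_H\subset S_{G\times H}$, we have $\|\varphi(x'\otimes\cdot\,)\|\leq1$ for all $x'\in S_G$, whence $|\varphi(x'\otimes y)|\leq\|y\|_Q$. This says that $\|\varphi(\,\cdot\otimes y)\|\leq\|y\|_Q$, and the claim follows.
\end{proof}

\heading{Multipliers and labelled trees}

For a standard dyadic interval $J=[a2^{-n},(a+1)2^{-n}]\subset[0,1]$, let $\iota_J\colon F\to F$ be the embedding obtained by rescaling $[0,1]$ onto $J$. Both $x_0$ and $x_1$ move the point $3/4$, so there is a non-degenerate interval $W\subset(0,1)$ disjoint from $x_0W$ and from $x_1W$. Fix pairwise disjoint standard dyadic intervals $W_1<\dots<W_4$ in $W$ and write $\iota_i=\iota_{W_i}$.

Consider the rooted tree of words in $\{1,2,3,4\}$; the \emph{level} of a vertex is its length. A \emph{label} consists of a sign $\pm$ and of the information ``marked'' or ``unmarked''. Let $\Omega$ be the compact space of all labellings of the vertices. For $\omega\in\Omega$ and a vertex $v$, denote by $\omega_v\in\Omega$ the labelling of the subtree rooted at~$v$.

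Fix $0<\eta<1$ and put $k_{\pm,h}=(1\pm h)/2$ for $h\in\{x_0,x_1\}$. Then
\begin{equation}\label{channel}
k_{+,h}^*\,x\,k_{+,h}+k_{-,h}^*\,x\,k_{-,h}=\tfrac12(x+h^{-1}xh)\qquad(x\in\C[F]).
\end{equation}
We define a finitely additive map $e$ from the clopen subsets of $\Omega$ to $\C[F]$ by induction on the number of levels involved, starting from $e(\Omega)=1$. If $A$ prescribes the label of the root and requires $\omega_i\in A_i$ for $i=1,\dots,4$, then
\begin{equation}\label{rec}
e(A)=\frac p2\sum_{h\in\{x_0,x_1\}}k_{b,h}^*\;\iota_1(e(A_1))\cdots\iota_4(e(A_4))\;k_{b,h},
\end{equation}
where $b$ is the prescribed sign, $p=\eta$ for a marked root and $p=1-\eta$ otherwise. The definition is consistent by~\eqref{channel} with $x=1$. Every $e(A)$ is a sum of elements of the form $y^*y$.

\begin{lemma}\label{measure}
Let $\varphi$ be a multiplier on $F$ and let ${\bf J}=(J_1,\dots,J_m)$ be pairwise disjoint standard dyadic intervals. There is a complex Borel measure $\mu_\varphi^{\bf J}$ on $\Omega^m$, of total variation at most $\|\varphi\|$, such that for clopen sets $A_i$
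$$\mu^{\bf J}_\varphi(A_1\times\dots\times A_m)=\varphi\big(\iota_{J_1}(e(A_1))\cdots\iota_{J_m}(e(A_m))\big).$$
It is the product of a complex measure on the signs with the law under which the vertices are marked independently with probability $\eta$.
\end{lemma}

\begin{proof}
The marks factor out by construction. It suffices to bound the total variation on the sign patterns $b$ of the first $t$ levels of the $m$ trees, for every $t$.

Choose one of $x_0,x_1$ at each of the vertices involved and use it in~\eqref{rec} in place of the average over $h$. This gives elements $y_b^*y_b$ with sum $1$. They lie in the group algebra of an \emph{amenable} subgroup $K$ of $F$, which depends only on the choices made. Indeed, if $K_1,\dots,K_4$ are amenable, then $\iota_1(K_1)\cdots\iota_4(K_4)$ is amenable and supported in $W$. Since $h$ preserves the order, the intervals $h^nW$ are pairwise disjoint, so the group obtained by adjoining $h$ is a wreath product with $\Z$ and is again amenable. One concludes by induction on $t$ and by taking a direct product over the $J_i$.

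If $|c_b|\leq1$, then $\sum c_by_b^*y_b$ is a contraction in $C^*_r(K)$. Lemma~\ref{Q} gives $\sum_b|\varphi(y_b^*y_b)|\leq\|\varphi\|$, and it remains to average over the choices.
\end{proof}

We write $\mu_\varphi$ when ${\bf J}=([0,1])$, so that $\mu_\varphi(A)=\varphi(e(A))$. For clopen $A$ put
$$[A]=\|e(A)\|_Q=\sup\{|\mu_\varphi(A)|:\|\varphi\|\leq1\}\leq1.$$
Suppose that $A$ requires $\omega_v\in A_v$ for each vertex $v$ of level $t$, and that it either prescribes all labels at levels $<t$ or leaves them all free. Then
\begin{equation}\label{product}
[A]\leq\prod_v\,[A_v].
\end{equation}
This follows by induction on $t$ from~\eqref{rec} and Lemma~\ref{Q}, using $\|k_{\pm,h}\|_1=1$ in the first case and~\eqref{channel} in the second.

\medskip

Let $Y$ be a set with a map $\kappa\colon Y^4\to Y$. An \emph{elementary map} is either a map $Y^{m+1}\to Y^m$ omitting one coordinate, or a map $Y^{m+3}\to Y^m$ applying $\kappa$ to four consecutive coordinates. A family $(P_m)_{m\geq1}$ of means on the sets $Y^m$ is \emph{stationary} if each elementary map sends the mean on its source to the mean on its target.

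On $\Omega$ we let $\kappa$ attach four labelled trees to a new root, which is unmarked and has sign~$+$. Given probability measures $P_m$ on $\Omega^m$, their \emph{$n$-th defect} is the largest value of $\|f_*P_{m'}-P_m\|$ over the elementary maps $f\colon\Omega^{m'}\to\Omega^m$ with $m\leq n$. The norm is total variation.

\begin{proposition}\label{almost}
Suppose that $\|\varphi\|\leq1$ and that $\operatorname{Re}\varphi\geq1-2\eta$ at $1$, $x_0$ and $x_1$. Then there are probability measures $P_m$ on $\Omega^m$ such that $\|P_1-\mu_\varphi\|$ and the $n$-th defect are $O(\sqrt\eta)$, with constants depending only on $n$. Under $P_m$ the vertices are marked with probability $\eta$, independently of each other and of the signs.
\end{proposition}

\begin{proof}
Represent $\varphi$ by maps $\alpha,\beta$ into the unit ball. The hypothesis gives $\|\beta(sg)-\alpha(s)\|\leq2\sqrt\eta$ for all $s\in F$ and $g\in\{1,x_0,x_1\}$. Right translation by a generator therefore changes $\alpha$ and $\beta$ by at most $4\sqrt\eta$, uniformly on $F$. The multiplier $\varphi(a^{-1}\cdot b)$ is represented by $\alpha(\,\cdot\,a)$ and $\beta(\,\cdot\,b)$. Hence, for fixed $a,b\in F$,
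\begin{equation}\label{inv}
\|\varphi(a^{-1}\cdot b)-\varphi\|=O(\sqrt\eta).
\end{equation}

Call ${\bf J}$ \emph{separated} if $J_1<\dots<J_m$ are pairwise disjoint and contained in $(0,1)$. Given two separated $m$-tuples, some $g\in F$ maps the first onto the second, affinely on each interval. Then $g\,\iota_{J_i}(\cdot)g^{-1}=\iota_{gJ_i}$, so by~\eqref{inv} and Lemma~\ref{measure} the two measures differ by $O(\sqrt\eta)$. Omitting a coordinate from $\mu^{\bf J}_\varphi$ amounts to omitting an interval from ${\bf J}$.

Next, let ${\bf J}'$ be obtained from ${\bf J}$ by replacing $J_i$ with the four rescaled copies of $W_1,\dots,W_4$ that it contains. Restrict $\mu_\varphi^{\bf J}$ to a given label of the $i$-th root. By~\eqref{rec}, the result is $p\,\mu_\psi^{{\bf J}'}$, where $\psi$ is the average over $h$ of the multipliers $\varphi\big(\iota_{J_i}(k_{b,h})^*\cdot\iota_{J_i}(k_{b,h})\big)$. By~\eqref{inv}, $\psi$ is within $O(\sqrt\eta)$ of $\varphi$ if $b=+$, and of $0$ if $b=-$. Thus $\mu_\varphi^{\bf J}$ is within $O(\sqrt\eta)$ of the image of $\mu_\varphi^{{\bf J}'}$ under the corresponding elementary map. This applies also to ${\bf J}=([0,1])$.

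Fix one separated $m$-tuple for each $m$, with measure $\mu_m$. The family $(\mu_m)$ satisfies the required estimates by the above. Write $\mu_m=u|\mu_m|$ with $|u|=1$. Then
$$\int|1-u|^2\,d|\mu_m|=2\|\mu_m\|-2\operatorname{Re}\varphi(1)\leq4\eta,\qquad 1-2\eta\leq\|\mu_m\|\leq1.$$
So $P_m=|\mu_m|/\|\mu_m\|$ is within $O(\sqrt\eta)$ of $\mu_m$. (We may assume $\eta<1/4$, the statement being trivial otherwise.)
\end{proof}

\heading{Stationary families}

For a Borel set $A\subset\Omega$, let $\M A$ be the set of those $\omega$ such that at least three of $\omega_1,\dots,\omega_4$ lie in $A$. Define a decreasing sequence by $A^{[0]}=A$ and $A^{[n+1]}=A\cap\M A^{[n]}$, and let $\core A$ be its intersection. Since $\core A=A\cap\M(\core A)$, we have
\begin{equation}\label{core}
\core A\subset\M^nA\qquad(n\geq0).
\end{equation}

Let $\cT$ be the set of finite ordered rooted binary trees. Write $s\wedge t$ for the tree whose root has left subtree $s$ and right subtree $t$. Put $\cZ=\cT\cup\{\infty\}$ and let $|z|$ denote the height of $z$, with $|\infty|=\infty$. Define $\kappa\colon\cZ^4\to\cZ$ as follows. If at most one entry is finite, the value is $\infty$. Otherwise it is $z_a\wedge z_b$, where $a<b$ are the positions of the two entries of least height, ties being resolved in favour of the left. In both cases $|\kappa(z_1,\dots,z_4)|$ is one more than the second smallest height.

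\begin{proposition}\label{trees}
Every stationary family of means on the sets $\cZ^m$ satisfies $P_1(\{\infty\})=1$.
\end{proposition}

We shall use this through the following consequence.

\begin{corollary}\label{persist}
Consider a sequence of families $(P_m)$ of probability measures on the spaces $\Omega^m$ whose $n$-th defect tends to $0$ for every $n$, and a sequence of Borel sets $A\subset\Omega$. If $P_1(A)\to1$, then $P_1(\core A)\to1$.
\end{corollary}

\begin{proof}
Let $R(\omega)$ be the least $n$ with $\omega\notin A^{[n]}$, or $\infty$ on $\core A$. For $\omega\in A$, it is one more than the second smallest of the $R(\omega_i)$. Induction on $R$ therefore defines a Borel map $z\colon\Omega\to\cZ$ with $|z|=R$, such that $z(\omega)$ is the one-vertex tree for $\omega\notin A$ and $z(\omega)=\kappa(z(\omega_1),\dots,z(\omega_4))$ for $\omega\in A$. Thus $z$ intertwines the two maps $\kappa$ outside a set whose measure tends to zero. Any limit along a free ultrafilter of the images of the $P_m$ under $z$ is then a stationary family of means, and Proposition~\ref{trees} applies.
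\end{proof}

\begin{proof}[Proof of Proposition~\ref{trees}]
Suppose that $P_1(\cT)>0$. We shall construct an invariant mean on~$F$.

\smallskip
\emph{Densities.} Let $\mathcal A$ be the algebra of bounded functions of $(z_i)_{i\in\Q}\in\cZ^{\Q}$ that depend on finitely many coordinates. Apply $P_m$ to these coordinates, taken in increasing order. By stationarity this defines a state $\E$ on $\mathcal A$, invariant under the group $\Gamma$ of increasing bijections of $\Q$. Through the GNS construction we regard the elements of $\mathcal A$ as random variables on a probability space. They are dense in $L^2$, and $\Gamma$ acts on $L^\infty$ preserving $\E$. In particular, every relation between finitely many $z_i$ is an event.

Let $I\subset\Q$ be the whole line or an open half-line. Let $(u_l)_{l\in I}$ be indicator functions with $\gamma u_l=u_{\gamma l}$ for all $\gamma\in\Gamma$ supported in $I$. Then $\E u_l^2$ is constant, and so is $\E u_lu_{l'}$ for $l\neq l'$. Hence the averages of the $u_l$ over arbitrary finite sets $S\subset I$ converge in $L^2$, as $|S|\to\infty$, to a single limit $\bar u$, which we call their \emph{density}. If $w\in L^\infty$ is fixed by all $\gamma$ supported in some neighbourhood of $l$, then $\E u_lw=\E u_{l'}w$ for all $l'$ near $l$. Averaging gives
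\begin{equation}\label{density}
\E u_lw=\E\bar uw.
\end{equation}

For $i\in\Q$ and $j\in\Z$, let $D_j(i)$ be the density of the events
$$\{|z_l|\leq|z_i|+j<\infty\},\qquad l>i.$$
Then $\gamma D_j(i)=D_j(\gamma i)$ for all $\gamma\in\Gamma$. Let $g(x)$ be the probability of at least two successes in four independent trials with success probability $x$. Given $w\in\mathcal A$, take $l$ beyond $i$ and beyond the coordinates on which $w$ depends. By stationarity we may replace $z_l$ with $\kappa(z_l,\dots,z_{l+3})$ when computing an expectation. Applying~\eqref{density} to each coordinate gives $\E D_{j+1}(i)w=\E g(D_j(i))w$. Therefore
$$D_j(i)\leq D_{j+1}(i)=g(D_j(i))\leq6D_j(i)^2.$$
Thus $D_j(i)$ is either $0$ or at least $1/6$, and the event
$$\Lambda_i=\{z_i\in\cT,\ D_j(i)=0\}$$
does not depend on $j$. Define $D'_j(i)$ and $\Lambda'_i$ in the same way with $l<i$.

\smallskip
\emph{A monotone subsequence.} The events $\Lambda_i$ and $\Lambda'_i$ cannot both be null. If they were, then by~\eqref{density} the probability that $z_i$ is finite and has least height among $z_1,\dots,z_N$ would be
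$$\E\,1_{z_i\in\cT}\,(1-D'_{-1}(i))^{i-1}(1-D_{-1}(i))^{N-i}\leq(5/6)^{N-1}.$$
This would give $P_1(\cT)\leq N(5/6)^{N-1}$ for every $N$. We assume that $\Lambda_i$ is not null; the other case is the mirror image of what follows. Almost surely:
\begin{itemize}
\item[(a)] on $\Lambda_i$, we have $|z_l|>|z_i|$ for all $l>i$;
\item[(b)] on $\Lambda_i$, every $l\in\Q$ with $|z_l|\leq|z_i|$ satisfies $\Lambda_l$.
\end{itemize}
Here~(a) follows from~\eqref{density} with $w=1_{\Lambda_i}$. For~(b), compute $D_0(i)$ and $D_0(l)$ from the same coordinates, to the right of both $i$ and $l$. Let $q$ be the density of the events $\Lambda_i$, $i\in\Q$. It is $\Gamma$-invariant and is not almost surely zero.

Fix integers $1\leq i\leq m$ and rationals $i\leq i_1<\dots<i_4<i+1$. On functions of the coordinates in $\{1,\dots,m\}\cup(m+1,\infty)$, substitute $\kappa(z_{i_1},\dots,z_{i_4})$ for $z_i$. This homomorphism preserves $\E$, so it extends to the weak closure. The densities $D_j(l)$ and $q$ can be computed by averaging far to the right. The substitution therefore fixes $q$ and the events $\Lambda_l$ for $l\in\{1,\dots,m\}\setminus\{i\}$. It sends $\Lambda_i$ to the event that $\Lambda$ holds at the position of the second smallest height among $z_{i_1},\dots,z_{i_4}$.

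By~(b), this is the event that at least two of $\Lambda_{i_1},\dots,\Lambda_{i_4}$ hold. By~(a) and~(b), on this event $\kappa(z_{i_1},\dots,z_{i_4})=z_{i_a}\wedge z_{i_b}$, where $a<b$ are the first two positions at which $\Lambda$ holds. Split according to $(a,b)$, and apply~\eqref{density} to the $b-2$ positions before $b$ at which $\Lambda$ fails. With $r(q)=\sum_{1\leq a<b\leq4}(1-q)^{b-2}$, we obtain
\begin{multline}\label{merge}
\E\,c(q)\,1_{\Lambda_1\cap\dots\cap\Lambda_m}\,f(z_1,\dots,z_m)\\
=\E\,c(q)\,r(q)\,1_{\Lambda_1\cap\dots\cap\Lambda_{m+1}}\,f(z_1,\dots,z_i\wedge z_{i+1},\dots,z_{m+1})
\end{multline}
for all bounded Borel functions $c$ and all bounded $f$ on $\cT^m$. The case $m=1$, $f=1$ gives $q=r(q)q^2$. Thus $r(q)=1/q$ and $q\geq1/6$ wherever $q>0$.

\smallskip
\emph{The invariant mean.} By~\eqref{density}, the formula
$$\nu_m(f)=\frac{\E\,1_{q>0}\,q^{-m}\,1_{\Lambda_1\cap\dots\cap\Lambda_m}\,f(z_1,\dots,z_m)}{\E\,1_{q>0}}$$
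defines a mean on $\cT^m$. By~\eqref{merge}, joining two neighbouring trees sends $\nu_{m+1}$ to $\nu_m$. If $\sigma\in\cT$ has $m$ leaves and ${\bf t}\in\cT^m$, let $\sigma[{\bf t}]$ be the result of grafting ${\bf t}$ onto the leaves of $\sigma$. It follows that ${\bf t}\mapsto\sigma[{\bf t}]$ sends $\nu_m$ to $\nu_1$, whatever $\sigma$ is.

Identify trees with standard dyadic subdivisions of $[0,1]$, and choose one reference tree for each number of leaves. Let $g_t\in F$ map the appropriate reference subdivision onto $t$, affinely on each piece. Every $a\in F$ maps some subdivision $\sigma$ onto some subdivision $\sigma'$ in this way, and then $a\,g_{\sigma[{\bf t}]}=g_{\sigma'[{\bf t}]}$ for all ${\bf t}$. The image of $\nu_1$ under $t\mapsto g_t$ is thus a left invariant mean on $F$, contradicting~\cite{OAI}.
\end{proof}

\begin{remark}
The method of~\cite{OAI} can be applied directly to the means $\nu_m$, which by~\eqref{density} are also compatible with omitting coordinates. Benyamini and Sternfeld~\cite{BSt} give a Lipschitz self-map $f$ of the unit ball of real $\ell^2$ with $\inf\|f(y)-y\|>0$. Fix a tree $\sigma$ with $n\geq2$ leaves. Define recursively $p(\sigma[t_1,\dots,t_n])=f\big(\frac1n\sum p(t_i)\big)$, and $p=0$ on all other trees. The mean of $\langle p(t_i),p(t_j)\rangle$ is the same for all $i\neq j$. Hence the averages $y_0,\dots,y_n$ of $p$ over $n+1$ consecutive blocks of $n$ trees are within $O(n^{-1/2})$ of each other in quadratic mean. Grafting each of the last $n$ blocks onto $\sigma$ gives the same estimate for $y_0$ and $\frac1n\sum_{i=1}^nf(y_i)$. Thus $f(y_0)-y_0$ is $O(n^{-1/2})$ in quadratic mean, which is absurd for large $n$.
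\end{remark}

\heading{A Cauchy sequence in the predual}

Let $d\geq4$ and put $\eta=100\cdot4^{-d}$. Let $C$ be the event that all vertices of level $d$ have sign $+$. For $A\subset\Omega$, let $\I A$ be the event that $\omega_v\in A$ for all \emph{marked} vertices $v$ of level $d$; on average there are $100$ of them. Set
$$A_k=\M^kC,\qquad B_k=\M^kC\cap\M^k\I A_k\qquad(k\geq0).$$
These sets are clopen, and $A_k$ depends only on the signs. Finally, let $L_{k,l}$ be the set of those $\omega\notin B_l$ whose root has sign $+$ and which lie in $A_k$ if their root is marked.

\begin{proposition}\label{leaf}
If $d$ is large enough, then $[L_{k,l}]\leq1-\eta/10$ for all $k\geq0$ and all $l\geq k+d$.
\end{proposition}

\begin{proof}
Otherwise, along a sequence $d\to\infty$ there are $k$, $l\geq k+d$ and a multiplier $\varphi$ of norm at most one such that $\mu_\varphi(L_{k,l})$ is real and exceeds $1-\eta/10$. The complement of $L_{k,l}$ has $|\mu_\varphi|$-measure less than $\eta/10$. Since the marks are independent of the signs, we get
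$$|\mu_\varphi|(B_l)<\eta/10,\qquad|\mu_\varphi|(\Omega\setminus A_k)<1/10.$$
Moreover, the $\mu_\varphi$-measure of the event that the root has sign $+$ has real part at least $1-\eta/5$. That measure equals
$$\tfrac12\varphi(1)+\tfrac18\big(\varphi(x_0)+\varphi(x_0^{-1})+\varphi(x_1)+\varphi(x_1^{-1})\big).$$
As $|\varphi|\leq1$, Proposition~\ref{almost} applies. It provides families $(P_m)$ with defects $O(2^{-d})$ such that $P_1(B_l)=O(2^{-d})$ and $\liminf P_1(A_k)\geq9/10$.

\smallskip
We first improve $9/10$ to $1$. Pass to a subsequence along which, for each $m$, the joint law under $P_m$ of the $m$ indicators of $A_k$ converges. The limit is a sequence of random bits whose law is unchanged by omitting terms. By Ryll-Nardzewski's form of de Finetti's theorem~\cite{RN}, it is a mixture of independent Bernoulli sequences, whose parameter $a$ has a law $\lambda$ with $\int a\,d\lambda\geq9/10$.

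For fixed $j$, condition $P_{j+m}$ on its first $j$ coordinates lying in $A_k$, and let $P^j_m$ be the law of the other $m$ coordinates. The probability of the condition tends to $\int a^jd\lambda\geq(9/10)^j$. So the defects of $(P^j_m)_m$ and the number $P^j_1(B_l)$ are still $O(2^{-d})$. The marks keep their law and remain independent of the signs.

Let $\theta(a)=4a^3-3a^4$ be the probability of at least three successes in four trials, and let $\theta_j$ be its $j$-th iterate. Using elementary maps to expand the last coordinate into $4^j$ coordinates, we find
$$\lim_{d\to\infty}P^j_1(\M^jA_k)=\frac{\int a^j\theta_j(a)\,d\lambda}{\int a^j\,d\lambda}.$$
The function $\theta$ is increasing on $[0,1]$, and $\theta(a)-a=a(1-a)(3a^2-a-1)$ is positive on $[4/5,1)$. Hence $\theta_j\to1$ uniformly on $[4/5,1]$, and the quotient tends to $1$ as $j\to\infty$.

We may thus let $j=j(d)\leq d$ tend to infinity so slowly that the family $P'=P^{j}$ has $j$-th defect at most $d^{-2}$ and satisfies
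$$P'_1(A_{k+j})\to1,\qquad P'_1(B_l)\to0.$$

Put $H=\core A_{k+j}$. This set depends only on the signs, and $H\subset A_l$ by~\eqref{core}. Corollary~\ref{persist} gives $P'_1(H)\to1$. Under $P'_1$, the law of each $\omega_i$ is within $4d^{-2}$ of $P'_1$, by one application of $\kappa$ and three omissions. Iterating, the law of $\omega_v$ is within $4/d$ of $P'_1$ for each $v$ of level $d$. Therefore
$$P'_1(\Omega\setminus\I H)\leq\eta\,4^d\big(P'_1(\Omega\setminus H)+4/d\big)\longrightarrow0.$$
A second application of Corollary~\ref{persist} gives $P'_1(\core\I H)\to1$. But by~\eqref{core},
$$H\cap\core\I H\ \subset\ A_l\cap\M^l\I A_l=B_l,$$
which contradicts $P'_1(B_l)\to0$.
\end{proof}

From now on we fix such a $d$. Given $k$ and $l$, let $N_t$ be the event that $\omega_v\notin B_l$ for all $v$ of level $t+d$. Let $\mathcal P_t$ be the partition of $\Omega$, into at most eight parts, generated by $\M^tC$, $\M^t\I A_k$ and $N_t$. We single out the part
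$$X_t=\M^tC\cap\M^t\I A_k\cap N_t.$$
Thus $X_k$ is the event that $B_k$ holds but $B_l$ holds nowhere at level $k+d$.

\begin{corollary}\label{small}
We have $[X_t]\leq2^{-t}$ for all $t,k\geq0$ and all $l\geq k+d$.
\end{corollary}

\begin{proof}
The event $X_0$ says precisely that $\omega_v\in L_{k,l}$ for all $v$ of level $d$. By~\eqref{product} and Proposition~\ref{leaf},
$$[X_0]\leq(1-\eta/10)^{4^d}\leq\exp(-10)<\tfrac12\,8^{-4}.$$
The set $X_{t+1}$ is a disjoint union of at most $8^4$ events, each of which prescribes the parts of $\mathcal P_t$ containing $\omega_1,\dots,\omega_4$. At least two of these four parts are $X_t$, because two subsets of size three in $\{1,2,3,4\}$ share at least two elements. Hence $[X_{t+1}]\leq8^4[X_t]^2$ by~\eqref{product}, and the estimate follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose integers $k_1=0,k_2,k_3,\dots$ recursively, with $k_{i+1}\geq k_i+d$. Put $m_1=0$ and $m_{i+1}=m_i+k_i+d$. Let $U_i$ be the event that $\omega_v\in B_{k_i}$ for some $v$ of level $m_i$, and let $Z_i=U_1\cap\dots\cap U_i$. The required sequence will be $e(Z_i)$.

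Let $i\geq2$ and suppose that $k_1,\dots,k_{i-1}$ have been chosen. Take $s\geq m_i$ such that $Z_{i-1}$ depends only on the labels at levels $<s$. For $k_i\geq s-m_i$, put $t=m_i+k_i-s$, and form $\mathcal P_t$ and $X_t$ with $(k,l)=(k_i,k_{i+1})$. The event
$$Z_i\setminus Z_{i+1}=(Z_{i-1}\cap U_i)\setminus U_{i+1}$$
is determined by the labels at levels $<s$ together with the parts of $\mathcal P_t$ containing the subtrees at level $s$. It is thus a disjoint union of at most $n(s)$ events to which~\eqref{product} applies, where $n(s)$ depends only on $s$.

In each of these events, some subtree at level $s$ lies in $X_t$. Indeed, all of them lie in $N_t$, since $U_{i+1}$ fails and $s+t+d=m_{i+1}$. Moreover, a tree in $\M Y\cap\M Y'$ always has a child in $Y\cap Y'$. Descending from a vertex that witnesses $U_i$, we therefore reach a vertex of level $s$ whose subtree lies in $\M^tC\cap\M^t\I A_{k_i}$. Corollary~\ref{small} now gives
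$$\|e(Z_i)-e(Z_{i+1})\|_Q=[Z_i\setminus Z_{i+1}]\leq n(s)\,2^{-t},$$
whatever the later choice of $k_{i+1}\geq k_i+d$. We choose $k_i$ so large that
$$n(s)\,2^{-t}\leq2^{-i}\qquad\text{and}\qquad4^{m_i}\,\theta_{k_i}\big(2^{-4^d}\big)\leq2^{-i}.$$
The second inequality can be arranged because $\theta(a)\leq4a^3$. By the first, the sequence $e(Z_i)$ is Cauchy.

For the multiplier $\one$, all signs are almost surely $+$, and then every $Z_i$ holds. So the coefficients of $e(Z_i)$ add up to $1$.

Let finally $\tau$ be the indicator function of the identity, that is, the canonical trace on $\C[F]$. It is invariant under conjugation and multiplicative over disjoint intervals. By~\eqref{channel} and~\eqref{rec}, under the probability measure $\mu_\tau$ the subtrees at any given level are independent with law $\mu_\tau$, and the root has sign $+$ with probability $1/2$. Thus $\mu_\tau(A_k)=\theta_k(2^{-4^d})$, and
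$$\tau(e(Z_i))\leq\mu_\tau(U_i)\leq4^{m_i}\mu_\tau(A_{k_i})\leq2^{-i}.$$
Since $e(Z_i)$ is a sum of elements $y^*y$, each of its coefficients is at most $\tau(e(Z_i))$ in absolute value. The sequence therefore tends to zero coefficientwise.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSt} Y.~Benyamini and Y.~Sternfeld, \emph{Spheres in infinite-dimensional normed spaces are Lipschitz contractible}, Proc. Amer. Math. Soc. \textbf{88} (1983), 439--445.

\bibitem{BF} M.~Bo\.zejko and G.~Fendler, \emph{Herz--Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group}, Boll. Un. Mat. Ital. A (6) \textbf{3} (1984), 297--302.

\bibitem{BS} M.~G. Brin and C.~C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. \textbf{79} (1985), 485--498.

\bibitem{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996), 215--256.

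\bibitem{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989), 507--549.

\bibitem{DCH} J.~De~Canni\`ere and U.~Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. \textbf{107} (1985), 455--500.

\bibitem{Fa} D.~S. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003), no.~45, 2409--2414.

\bibitem{Fu} K.~Fujiwara, \emph{Thompson's group $F$ is not weakly amenable}, preprint (2026), arXiv:2610.27932.

\bibitem{HK} U.~Haagerup and J.~Kraus, \emph{Approximation properties for group C*-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. \textbf{344} (1994), 667--699.

\bibitem{HdL} U.~Haagerup and T.~de~Laat, \emph{Simple Lie groups without the approximation property}, Duke Math. J. \textbf{162} (2013), 925--964.

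\bibitem{LdS} V.~Lafforgue and M.~de~la~Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{Mo} J.~T. Moore, \emph{Fast growth in the F\o lner function for Thompson's group $F$}, Groups Geom. Dyn. \textbf{7} (2013), 633--651.

\bibitem{vN} J.~von Neumann, \emph{Probabilistic logics and the synthesis of reliable organisms from unreliable components}, in: Automata Studies, Princeton Univ. Press, 1956, 43--98.

\bibitem{OAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Os} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Oz} N.~Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. \textbf{52} (2012), 333--344.

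\bibitem{OP} N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem{RN} C.~Ryll-Nardzewski, \emph{On stationary sequences of random variables and the de Finetti's equivalence}, Colloq. Math. \textbf{4} (1957), 149--156.

\end{thebibliography}
\end{document}
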